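# Sharp well-posedness for the NLS hierarchy, and Wick-ordered NLS below $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every flow of the NLS (AKNS) hierarchy, focusing or defocusing, is globally well-posed in $H^s(\mathbb R)$ for all $s>-\frac12$, and this range is sharp. On the circle, the flow of order $m$ is globally well-posed in $H^s$ exactly when $s\ge\frac m2-1$. The Wick-ordered cubic NLS on the circle is globally well-posed for $s\ge-\frac13$, and in the focusing case it is ill-posed for every $s<-\frac13$. The proofs rest on a Phragmén–Lindelöf argument for the time part of the Lax pair.

## 1. Results

Let $\mathbb X$ be $\mathbb R$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $q:\mathbb X\to\mathbb C$ put $r=\epsilon\bar q$, where $\epsilon=1$ (defocusing) or $\epsilon=-1$ (focusing). The Riccati equations
$$w'=r-\lambda w-qw^2,\qquad v'=q+\lambda v-rv^2 \tag{1}$$
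have unique formal solutions $\mathsf w=\sum_{k\ge1}\mathsf w_k\lambda^{-k}$ and $\mathsf v=\sum_{k\ge1}\mathsf v_k\lambda^{-k}$. Write $\mathsf b=-\mathsf v/(1-\mathsf v\mathsf w)=\sum\mathsf b_k\lambda^{-k}$, so that
$$\mathsf b_1=q,\quad \mathsf b_2=q',\quad \mathsf b_3=q''-2q^2r,\quad \mathsf b_4=q'''-6qrq'.$$
Let $\mathcal P_m$ be the real vector space of polynomials $p(\lambda)=\sum_{k=0}^mp_k\lambda^k$ with $p(i\mathbb R)\subset i\mathbb R$. The flows of the hierarchy are
$$q_t=\sum_{k=0}^mp_k\mathsf b_{k+1}=p(\partial_x)q+\text{nonlinear terms}. \tag{2}$$
Cubic NLS is $p=i\lambda^2$ and complex mKdV is $p=-\lambda^3$. The $j$th equation of Adams [1] is $p=(-1)^{j+1}i\lambda^{2j}$.

A *smooth solution* is one in $C^\infty(\mathbb R;H^\infty)$, where $H^\infty=\bigcap_kH^k$. We show below that each datum in $H^\infty$ has exactly one. As in [11, 15], an equation is *globally well-posed in $H^s$* if, for each $t_0>0$, the solution map extends continuously from $H^\infty$ to a map $H^s\to C([-t_0,t_0];H^s)$. Throughout, $m\ge2$.

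**Theorem 1.** Let $\mathbb X=\mathbb R$, $\epsilon=\pm1$ and $s>-\frac12$. Then (2) is globally well-posed in $H^s$ for every $p\in\mathcal P_m$. The solution depends continuously on $(p,q(0))$, and the flows commute. If $p$ is a monomial of degree $m$, well-posedness fails for every $s\le-\frac12$.

**Theorem 2.** Let $\mathbb X=\mathbb T$ and $\epsilon=\pm1$. The positive assertions of Theorem 1 hold for $s\ge\frac m2-1$. If $\deg p=m$, well-posedness fails for every $s<\frac m2-1$.

Write $\langle f\rangle$ for the mean over $\mathbb T$. The Wick-ordered cubic NLS is
$$iq_t=-q''+2\epsilon\big(|q|^2-2\langle|q|^2\rangle\big)q. \tag{3}$$

**Theorem 3.** For $\epsilon=\pm1$ and $s\ge-\frac13$, equation (3) is globally well-posed in $H^s(\mathbb T)$. For $\epsilon=-1$, well-posedness fails for every $s<-\frac13$.

We do not settle the defocusing case of (3) for $-\frac12<s<-\frac13$. We make no claim of unconditional uniqueness.

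### Previous results

*The line.* For even $m\ge4$, Adams [1] proved global well-posedness for $s\ge\frac{m-2}4$. Grünrock [9] proved local well-posedness at the same threshold for the real mKdV hierarchy, where $m$ is odd. Adams raised the question of using integrability to go lower and to treat the circle.

The range $s>-\frac12$ was known for $m=2,3$ by Harrop-Griffiths, Killip and Vişan [11], who used commuting flows [15] and local smoothing. For the KdV hierarchy, Klaus, Koch and Liu [17] reached $H^{-1}(\mathbb R)$. To my knowledge, the positive part of Theorem 1 is new for every $m\ge4$. The negative part follows the idea of [11].

*The circle.* The thresholds in Theorem 2 were known for $m=2,3$ [3, 4, 10]. T. Kato [13] proved unconditional well-posedness for $m=4$ and $s\ge1$, and Kato and Tsugawa [14] treated the real-valued case $m=5$. Theorem 2 gives the sharp result for all orders.

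*Wick ordering.* Equation (3) is well-posed in Fourier–Lebesgue spaces (see [20]) and ill-posed in $H^s$ for $s\le-\frac12$ [19]. There are probabilistic results below $L^2$ [5], recently including white noise [6]. For general data in negative Sobolev spaces, Guo and Oh [10] constructed solutions when $s>-\frac18$, without uniqueness or continuous dependence. To my knowledge, Theorem 3 is the first well-posedness result for (3) in any $H^s$ with $s<0$.

### Method

The time part of the Lax pair has a fundamental matrix $T$ that is entire in $\lambda$. In two wide sectors, $T$ can be expressed through solutions of (1) and the flux of a conservation law, which we control at low regularity. In the remaining narrow sectors we know only that $T$ has finite order. The Phragmén–Lindelöf principle then compares two solutions with constants independent of their smoothness.

This use of entire functions is modelled on proofs of the Borg–Marchenko theorem [2]. Zhang [23] recently compared time transfer matrices to prove uniqueness for the defocusing hierarchy in an almost periodic setting.

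## 2. Preliminaries

The Fourier transform is unitary. On $\mathbb T$, integrals in $\xi$ are sums. Put
$$\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Q=\begin{pmatrix}0&q\\r&0\end{pmatrix},\quad U=\tfrac\lambda2\sigma+Q,\quad W=\begin{pmatrix}1&v\\w&1\end{pmatrix}.$$
Let $G=\frac12W\sigma W^{-1}$, formed with the series $\mathsf v,\mathsf w$. Its first row is $(\mathsf a,\mathsf b)$, where $\mathsf a+\mathsf b\mathsf w=\frac12$. Let $V$ be the polynomial part in $\lambda$ of $pG$. It is traceless. We use two classical algebraic facts [8]:

* Equation (2) is equivalent to $U_t-V_x+[U,V]=0$.
* The derivative of $H_k=\int q\,\mathsf w_{k+1}\,dx$ along the vector field (2) vanishes.

Each monomial of $\mathsf w_k$ or $\mathsf b_k$ has an odd number $d$ of factors and $k-d$ derivatives. The quadratic part of $H_k$ is $\epsilon\int(i\xi)^k|\hat q|^2$.

### Existence of smooth solutions

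We follow Saut [22]. Add $-\nu(-\partial_x^2)^mq$ to the right side of (2), with $0<\nu<1$. This gives a semilinear parabolic equation, along which $\|q\|_2$ does not increase.

Consider a monomial with $d\ge4$ factors and $2K+2-d$ derivatives. Integration by parts and the Gagliardo–Nirenberg inequality bound its integral by $C(\|q\|_2)\|q\|_{H^K}^{2-1/K}$. Apply this with $K=k$ and $K=k+m$ to $e_k=\epsilon(-1)^k\operatorname{Re}H_{2k}$ and its time derivative. We obtain
$$e_k\ge\tfrac12\|\partial_x^kq\|_2^2-C,\qquad \dot e_k\le-\nu\|\partial_x^{k+m}q\|_2^2+C\nu .$$
So the solutions are global, and bounded in every $H^k$ on bounded time intervals, uniformly in $\nu$. Arzelà–Ascoli gives a smooth solution of (2) as $\nu\to0$. For negative times, replace $p$ by $-p$.

### Solving the Riccati equations

Fix $s_0\in(-\frac12,0)$ and put $\delta=s_0+\frac12$. Define
$$\Sigma_R=\Big\{\lambda\in\mathbb C:\ |\lambda|\ge R,\ |\operatorname{Re}\lambda|\ge|\lambda|\sin\tfrac{\pi}{16m}\Big\}.$$
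For $\lambda\in\Sigma_1$ write $\kappa=|\lambda|$, and set
$$\|f\|_{a,\kappa}=\|(\kappa^2+\xi^2)^{a/2}\hat f\|_2,\quad \|f\|_Y=\kappa^{-\delta}\|f\|_{s_0,\kappa},\quad \|f\|_Z=\kappa^{-\delta}\|f\|_{s_0+1,\kappa}.$$
Uniformly in $\lambda$ and in intervals $I\subset\mathbb X$,
$$\begin{gathered}\|f\|_\infty+\kappa^{1/2}\|f\|_2\lesssim\|f\|_Z,\qquad \|fg\|_Z\lesssim\|f\|_\infty\|g\|_Z+\|f\|_Z\|g\|_\infty,\\ \|fg\|_Y+\Big|\int_Ifg\Big|\lesssim\|f\|_Y\|g\|_Z,\qquad \|(\lambda\pm\partial)^{-1}f\|_Z\lesssim\|f\|_Y.\end{gathered}\tag{4}$$
The first line consists of the Sobolev and Moser inequalities. They show that multiplication by $g\in Z$ is bounded on $L^2$ and on $Z$, hence on $Y$ by interpolation and duality. The integral bound holds because $1_I$ is a multiplier on $H^{-s_0}$, uniformly in $I$. The last bound follows from $|\lambda\pm i\xi|\approx\kappa+|\xi|$.

Suppose $q\in H^\infty$ and $\|q\|_Y$ is small. By (4), the equations
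$$w=(\lambda+\partial)^{-1}(r-qw^2),\qquad v=-(\lambda-\partial)^{-1}(q-rv^2)$$
are solved by contraction in a small ball of $Z$. The solutions are Lipschitz in $q$ from $Y$ to $Z$, smooth in $q$, and holomorphic in $\lambda$. They lie in $H^\infty$ by bootstrapping. From the equations and their $\lambda$-derivatives,
$$\|v\|_Z+\|w\|_Z+\kappa\|\partial_\lambda w\|_Z\lesssim\|q\|_Y\le\kappa^{-\delta}\|q\|_{H^{s_0}}. \tag{5}$$
Uniqueness gives $v(-\bar\lambda)=\epsilon\overline{w(\lambda)}$.

For $w=w(\lambda)$ and $v=v(\mu)$, put $\gamma(\lambda,\mu)=vw/(1-vw)$. Differentiating $vw$ by means of (1) yields
$$qw+rv=(\lambda-\mu)\gamma-\partial_x\log(1-vw). \tag{6}$$
Let $\rho=qw$ and $A(\lambda)=\int\rho\,dx$. Taking $\mu=\lambda$ gives $\int rv=-A$. In particular $\overline{A(\kappa)}=-A(-\kappa)$.

### Time evolution

Let $q$ be a smooth solution with $\|q(t)\|_Y$ small. By the zero-curvature equation, the function $e=w_t-(V_{21}-2V_{11}w-V_{12}w^2)$ satisfies $(\lambda+\partial)e=-2qwe$. Hence $e=0$ by (4). The same argument applies to $v$. Thus
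$$UW-W_x=W\Lambda,\qquad VW-W_t=W\Gamma, \tag{7}$$
where
$$\Lambda=\operatorname{diag}\big(\tfrac\lambda2+qw,\,-\tfrac\lambda2+rv\big),\qquad\Gamma=\operatorname{diag}\big(V_{11}+V_{12}w,\,-V_{11}+V_{21}v\big).$$
Zero curvature now reads $\Lambda_t=\Gamma_x$. With $j=\Gamma_{11}-p/2\in H^\infty$, we get $\rho_t=j_x$. So $A(\lambda)$ is conserved. Define the *phase*
$$\phi(x,t,\lambda)=\tfrac12tp(\lambda)+\int_0^tj\,dt',\qquad\text{so that}\quad\phi_x=\rho(t)-\rho(0). \tag{8}$$

Let $T(x,t,\lambda)$ solve $T_t=VT$ with $T|_{t=0}=\mathrm{Id}$. It is entire in $\lambda$ and has determinant 1. By Grönwall's inequality,
$$|T^{\pm1}|\le\exp\big(C_{q,p,t}(1+|\lambda|)^m\big). \tag{9}$$
We will never need a bound on this constant. Wherever $W$ is defined, (7) gives
$$T=W(t)\,D\,W(0)^{-1},\qquad D=\operatorname{diag}\Big(e^{\phi},\ e^{-\phi}\frac{\det W(0)}{\det W(t)}\Big). \tag{10}$$

These identities, and the bounds of the next section, also hold when $p$ depends piecewise smoothly on $t$. One replaces $tp$ by $\int_0^tp\,dt'$.

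## 3. A priori bounds

Bounds of the following kind are due to Killip, Vişan and Zhang [16] and to Koch and Tataru [18]. We prove the form we need.

**Proposition 4.** Smooth solutions satisfy the following, uniformly in $p$ and $t$.

(a) If $-\frac12<s<0$, then $\|q(t)\|_{s,N}\lesssim\|q(0)\|_{s,N}$ for all $N\ge N_0(s,\|q(0)\|_{H^s})$.

(b) If $s\ge0$, then $\|q(t)\|_{H^s}\le C(s,\|q(0)\|_2)\|q(0)\|_{H^s}$.

(c) If $s>-\frac12$ and the data lie in a precompact subset of $H^s$, then $\int_{|\xi|>N}|\xi|^{2s}|\hat q(t)|^2\to0$ uniformly as $N\to\infty$.

*Proof.* Put $\alpha(\kappa)=\epsilon\operatorname{Re}A(\kappa)=\frac\epsilon2(A(\kappa)-A(-\kappa))$. By (4) and (5),
$$\alpha(\kappa)=\int\frac{\kappa|\hat q|^2}{\kappa^2+\xi^2}\,d\xi+O(\|q\|_Y^4).$$
For $s<0$, take $s_0=s$. Then $\int_N^\infty\kappa^{2s}\alpha\,d\kappa\approx\|q\|_{s,N}^2$ as long as $N^{-\delta}\|q\|_{s,N}$ is small. Conservation and a continuity argument give (a), and hence (c) for $s<0$.

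Now let $s\ge0$. Constants may depend on the conserved norm $\|q\|_2$, and we take $\kappa\gg1+\|q\|_2^2$. Iterating the equation for $w$ gives $A=\sum_{l\ge1}A_l$. Here $A_l$ is a sum of at most $4^l$ terms, each a bounded multiple of
$$\int_{\xi_1+\dots+\xi_{2l}=0}\mathfrak m\prod_i\hat f_i(\xi_i),\qquad\mathfrak m=\prod_{e=1}^{2l-1}(\kappa+i\zeta_e)^{-1},$$
where $f_i\in\{q,r\}$ and each $\zeta_e$ is a sum of some of the $\xi_i$. Multiplication by $|\kappa+i\xi|^{-1}$ maps $L^2$ to $L^1$ with norm $O(\kappa^{-1/2})$, and $L^2$ to $L^2$ with norm $\kappa^{-1}$. Young's inequality and induction therefore give, for arbitrary $f_i$,
$$\int|\mathfrak m|\prod|\hat f_i|\le C^l\kappa^{-l}\prod\|f_i\|_2. \tag{11}$$

Fix an integer $n\ge3s+1$. By partial fractions, choose real $c_k$ with
$$\sum_{k=1}^{n+1}c_k\frac{k\kappa}{k^2\kappa^2+\xi^2}=\frac{\kappa\,\xi^{2n}}{\prod_{k=1}^{n+1}(k^2\kappa^2+\xi^2)}.$$
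The operation $\mathcal DF(\kappa)=\frac12\sum c_k(F(k\kappa)-F(-k\kappa))$ annihilates $\kappa^{-1},\dots,\kappa^{-2n}$. Let $\xi_*=\max|\xi_i|$. For $2\le l<2s+2$, Taylor expansion in $1/\kappa$ gives
$$|\mathcal D\mathfrak m|\lesssim|\mathfrak m|\min(1,\xi_*/\kappa)^{2n+2-2l}\le|\mathfrak m|(\xi_*/\kappa)^{2s}.$$
The two largest $|\xi_i|$ are comparable. So by (11), these terms contribute $O(\kappa^{-2s-2}\|q\|_{H^s}^2)$ to $\mathcal DA$. The terms with $l\ge2s+2$ obey the same bound directly by (11). Hence
$$\int_N^\infty\kappa^{2s}\,\epsilon\,\mathcal DA\,d\kappa=\int h_N|\hat q|^2d\xi+O\big(N^{-1}\|q\|_{H^s}^2\big),$$
where $h_N(\xi)\approx|\xi|^{2s}\min(1,|\xi|/N)^{2n-2s}$. The left side is conserved. A fixed large $N$ gives (b), and then $N\to\infty$ gives (c). ∎

In particular, for data bounded in $H^{s_0}$, formulas (5)–(10) hold for all $t$ on a common set $\Sigma_{R_0}$. There $W=\mathrm{Id}+O(\kappa^{-\delta})$ and $\int_I\rho=O(\kappa^{-2\delta})$.

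## 4. The comparison lemma

**Lemma 5.** Let $q_n,\tilde q_n$ be smooth solutions of equations of the form (2), each with its own polynomial in $\mathcal P_m$. Suppose the data are bounded in $H^{s_0}$ and $\|q_n(0)-\tilde q_n(0)\|_{H^{s_0}}\to0$. Let $\mathcal T\subset\mathbb R$, and let $R_0$ be large. Assume:

1. $|\phi_n|+|\tilde\phi_n|\le C|\lambda|^m$ on $\mathbb X\times\mathcal T\times\Sigma_{R_0}$.
2. There is $\omega(R)$, tending to $0$ as $R\to\infty$, such that for all $L>R\ge R_0$,
$$\limsup_{n\to\infty}\ \sup\big\{|\phi_n-\tilde\phi_n|:\ x\in\mathbb X,\ t\in\mathcal T,\ \lambda\in\Sigma_R,\ |\lambda|\le L\big\}\le\omega(R).$$

Then for each $\lambda\in\Sigma_{R_0}$, both $w_n-\tilde w_n$ and $\operatorname{Re}(\phi_n-\tilde\phi_n)$ tend to $0$ uniformly on $\mathbb X\times\mathcal T$.

*Proof.* All suprema below include $(x,t)\in\mathbb X\times\mathcal T$. The matrix $M_n=\tilde T_nT_n^{-1}$ is entire in $\lambda$. On $\Sigma_{R_0}$, omitting the index $n$, formula (10) gives
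$$M=\tilde W(t)\tilde DD^{-1}W(t)^{-1}+\tilde W(t)\tilde D\big[\tilde W(0)^{-1}W(0)-\mathrm{Id}\big]D^{-1}W(t)^{-1}. \tag{12}$$
By assumption 1, $|M_n|\le Ce^{C|\lambda|^m}$ there, uniformly in $n$. The bracket tends to zero uniformly, since $W$ is Lipschitz in $q$. So assumption 2 gives, for large $R$ and every $L$,
$$\limsup_n\sup_{\lambda\in\Sigma_R,\ |\lambda|\le L}|M_n-\mathrm{Id}|\lesssim R^{-\delta}+\omega(R).$$

On $\Omega=\mathbb C\setminus\Sigma_R$, consider
$$F_n(\lambda)=(M_n(\lambda)-\mathrm{Id})\exp\big(-(\lambda/R)^{4m}\big).$$
For $|\lambda|\le R$, the exponential has modulus between $e^{-1}$ and $e$. On the rest of $\overline\Omega$ we have $|\arg\lambda^{4m}|\le\pi/4$, so its modulus is at most $\exp(-\frac12|\lambda/R|^{4m})$.

By (9), for fixed $n,x,t$ the function $F_n$ tends to zero at infinity in $\overline\Omega$. The maximum principle thus bounds $F_n$ by its values on $\partial\Omega\subset\Sigma_R$. The part of $\partial\Omega$ with $|\lambda|>L$ contributes at most $R^{-\delta}$ once $L$ is large, uniformly in $n$. Therefore
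$$\limsup_n\sup_{|\lambda|\le R}|M_n-\mathrm{Id}|\lesssim R^{-\delta}+\omega(R).$$
Letting $R\to\infty$ shows that $M_n(\lambda)\to\mathrm{Id}$ for each $\lambda$, uniformly in $(x,t)$.

For fixed $\lambda\in\Sigma_{R_0}$, (12) now gives $\tilde W(t)\tilde DD^{-1}-W(t)\to0$. The first column says that $e^{\tilde\phi_n-\phi_n}(1,\tilde w_n)-(1,w_n)\to0$, which proves the lemma. ∎

To recover $q$ from $w$, use $r=(\kappa+\partial)w+qw^2$ at $\lambda=\kappa$. By (5), $\|w\|_{H^{(1+\delta)/2}}\lesssim\kappa^{-\delta/2}$, so $\|qw^2\|_{H^{s_0}}\lesssim\kappa^{-\delta}$. Hence, on bounded subsets of $H^{s_0}$,
$$\|q-\tilde q\|_{H^{-1}}\lesssim\kappa\|w(\kappa)-\tilde w(\kappa)\|_2+\kappa^{-\delta}. \tag{13}$$

**Reduction.** Choose $s_0\le s$, and write $C_t$ for continuous functions on $[-t_0,t_0]$. Let $q_n$ be smooth solutions whose data are Cauchy in $H^s$. For Theorems 1 and 2, assume also that their polynomials converge.

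Well-posedness and joint continuity follow once every such sequence is Cauchy in $C_tH^s$. So does uniqueness of smooth solutions, by alternating two solutions with the same datum. By (13) and Proposition 4(c), it suffices to prove:
$$w_n(\kappa)\text{ is Cauchy in }C_tL^2\text{ for every large }\kappa. \tag{14}$$
We apply Lemma 5 to arbitrary pairs of subsequences, with $\mathcal T=[-t_0,t_0]$. On $\mathbb T$, its conclusion already implies (14).

## 5. Proof of Theorem 1

**Well-posedness.** Since $j$ vanishes at $x=-\infty$, formula (8) gives
$$\phi=\tfrac12tp(\lambda)+\int_{-\infty}^x\big(\rho(t)-\rho(0)\big)=\tfrac12tp(\lambda)+O(\kappa^{-2\delta}). \tag{15}$$
So Lemma 5 applies. At $\lambda=\kappa$, both $w_n$ and $\operatorname{Re}\phi_n$ are uniformly Cauchy in $(x,t)$. By (4), so is $\int_{-\infty}^x\rho_n(0)$. Then (15) shows that $\operatorname{Re}\int_{-\infty}^x\rho_n(t)$ is uniformly Cauchy.

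Identity (6) with $(\lambda,\mu)=(\kappa,-\kappa)$ reads
$$2\operatorname{Re}\rho=\frac{2\epsilon\kappa|w|^2}{1-\epsilon|w|^2}-\partial_x\log(1-\epsilon|w|^2).$$
Hence the functions $\int_{-\infty}^x|w_n|^2/(1-\epsilon|w_n|^2)$ are uniformly Cauchy on $\mathbb R\times[-t_0,t_0]$. Each converges as $x\to\pm\infty$, uniformly in $t$. It follows that $\int_{|x|>L}|w_n|^2\to0$ as $L\to\infty$, uniformly in $n$ and $t$. Together with the uniform convergence of $w_n$, this proves (14).

**Commutation.** Starting from one smooth datum, run $2p$ on $[0,\frac12]$ and then $2\tilde p$ on $[\frac12,1]$. Compare this with the flow of $p+\tilde p$. By (15), Lemma 5 with $\mathcal T=\{1\}$, and (13), the two agree at $t=1$. So the flows commute on $H^\infty$, and by continuity on $H^s$.

**Sharpness.** With $u=(\lambda-\partial)^{-1}q$, the cubic part of $\mathsf b$ is
$$-(\lambda-\partial)^{-1}(ru^2)-u^2(\lambda+\partial)^{-1}r.$$
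So the integral of the cubic part of $\mathsf b_{m+1}$ equals
$$-\frac{\epsilon\, i^{m-2}}{\sqrt{2\pi}}\iint P(\xi,\xi')\,\hat q(\xi)\hat q(\xi')\overline{\hat q(\xi+\xi')}\,d\xi\,d\xi', \tag{16}$$
where $P$ is the coefficient of $y^{m-2}$ in
$$\frac1{(1-\xi y)(1-\xi'y)}\Big(1+\frac1{1-(\xi+\xi')y}\Big).$$
Note that $P>0$ for $\xi,\xi'>0$, and that $P(\xi,0)=m\xi^{m-2}$.

Let $p=p_m\lambda^m$. Take $\hat q(0)=\theta\chi$, where $0\le\chi\in C_c^\infty(0,\infty)$ is positive on $[1,3]$ and $\theta>0$ is small. The nonlinearity lies in $C_tL^1$, so $\hat q(t,\xi)$ is continuous by Duhamel's formula. By (16), $\partial_t\hat q(0,0)=c\theta^3+O(\theta^5)$ with $c\ne0$. Thus $\hat q(\tau,0)\ne0$ for some $\tau>0$.

The rescaled solutions $q_\nu(t,x)=\nu q(\nu^mt,\nu x)$ satisfy $\|q_\nu(0)\|_{H^s}\lesssim\theta\nu^{s+1/2}$. As $\nu\to\infty$, the norm $\|q_\nu(\tau\nu^{-m})\|_{H^s}$ stays bounded below if $s<-\frac12$, and tends to infinity if $s=-\frac12$. Since $\theta$ is arbitrarily small, continuity at $0$ fails in both cases. ∎

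## 6. Proof of Theorem 2

On $\mathbb T$, formula (8) gives
$$\phi=\tfrac12tp(\lambda)+\int_0^t\langle j\rangle\,dt'+O(\kappa^{-2\delta}). \tag{17}$$
Put $S_k=\lambda^k\big(w-\sum_{l=1}^k\mathsf w_l\lambda^{-l}\big)$, so that $S_0=w$. From $\mathsf a+\mathsf b\mathsf w=\frac12$ we get
$$j=\sum_{k=1}^mp_k\sum_{l=1}^k\mathsf b_l\,S_{k-l}. \tag{18}$$
We have $S_{k+1}=\lambda S_k-\mathsf w_{k+1}$ and $\mathsf w_{k+1}=-\mathsf w_k'-q\sum_{l=1}^{k-1}\mathsf w_l\mathsf w_{k-l}$. Induction starting from (1) then gives
$$(\lambda+\partial)S_k=\mathsf w_{k+1}-qwS_k-q\sum_{l=1}^k\mathsf w_lS_{k-l}. \tag{19}$$

**Well-posedness.** Let $X_k=H^{m/2-k}(\mathbb T)$. Since $X_0$ is an algebra, duality and interpolation give $X_k\cdot X_l\subset X_{k+l}$ for $k,l\ge0$ with $k+l\le m$.

By Proposition 4, the functions $q_n(t)$ lie in a precompact subset of $X_1$. So for $k\le m$, the coefficients $\mathsf w_k$ and $\mathsf b_k$ lie in precompact subsets of $X_k$. The operators $(\lambda+\partial)^{-1}:X_{k+1}\to X_k$ are uniformly bounded. They tend to zero strongly as $\lambda\to\infty$ in $\Sigma_1$, hence uniformly on precompact sets.

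We claim that $\|S_k\|_{X_k}\to0$ as $\lambda\to\infty$ for $0\le k<m$, uniformly in $n$ and $t$. In (19), the contribution of $\mathsf w_{k+1}$ tends to zero by precompactness.

* For $k=0$, we have $\|qw^2\|_{X_1}\lesssim\|w\|_\infty\|w\|_{X_0}$. This term is absorbed on the left, by (5).
* For $k\ge1$, we absorb $\|qwS_k\|_{X_{k+1}}\lesssim\|w\|_{X_0}\|S_k\|_{X_k}$. The last sum tends to zero in $X_{k+1}$ by induction.

This proves the claim. By (18), $j\to0$ in $X_m$, so $\langle j\rangle\to0$ uniformly. Now (17) verifies the assumptions of Lemma 5, and (14) follows. Commutation follows as on the line.

**Sharpness.** Let $m\ge3$, $p_m\ne0$ and $a=\frac m2-1$. The data $q_N(0)=1+N^{-a}e^{iNx}$ converge to $1$ in $H^s$ for $s<a$. By uniqueness, $q_N$ has period $2\pi/N$ in $x$. Write
$$q_N(t,x)=y(t)+N^{-a}g(t,Nx),\qquad g=\sum_{n\ne0}g_n(t)e^{inx}.$$
Proposition 4(b) bounds $g$ in every $H^k$, uniformly in $N$ and $t$. Conservation of mass gives $|y|\to1$.

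Expand any monomial in $y$ and $g$. Terms with exactly one factor of $g$ or $\bar g$ have mean zero. Terms with $l\ge2$ such factors and $d$ derivatives are $O(N^{d-la})$. For $k>2a$, conservation of $H_k$ therefore gives $\sum n^k|g_n(t)|^2\to1$, uniformly in $t$. Using $k=2m,2m+1,2m+2$, we obtain
$$\sum n^{2m}(n-1)^2|g_n|^2\to0,\qquad |g_1|\to1.$$

Now take the mean of (2). The solution with datum $1$ has the form $e^{\beta t}$. By phase invariance, the terms without $g$ contribute $\beta y+o(1)$. Only the cubic part of $\mathsf b_{m+1}$ has enough derivatives to contribute anything else in the limit. By (16),
$$\dot y=\big(\beta-2\epsilon m\,i^{m-2}p_m\big)y+o(1).$$
So $\langle q_N(t)\rangle$ does not converge to $e^{\beta t}$ for small $t>0$.

For $m=2$ the failure is known [10]. It also follows from Theorem 3 with the data $1+e^{iNx}$, since NLS and (3) differ by the factor $e^{4i\epsilon t\langle|q|^2\rangle}$. ∎

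## 7. Proof of Theorem 3

Equation (3) is (2) with $m=2$ and $p=i\lambda^2+4i\langle qr\rangle$. Take $s_0=-\frac25$, so that $\delta=\frac1{10}$. In this section $|t|\le t_0$ and $\kappa$ is large. Constants may depend on $t_0$ and on a bound for $\|q(0)\|_{H^{-1/3}}$. Put
$$\eta(\kappa)=\sup_t\|q(t)\|_Y .$$
Then $\kappa^\delta\eta(\kappa)$ is nonincreasing. By Proposition 4(a),
$$\kappa^{1/3}\eta(\kappa)^2\lesssim\kappa^{2/15}\|q(0)\|_{-2/5,\kappa}^2\lesssim1. \tag{20}$$

### 7.1. The phase

By (18), $j=i\big(q(\lambda w-r)+q'w\big)$. Integrating by parts and using (1),
$$\langle j\rangle=i\langle2\lambda\rho-2qr+\rho^2\rangle. \tag{21}$$
In (17), the mass term cancels against the Wick term in $p$. Therefore
$$\phi=it\big(\tfrac12\lambda^2+2\lambda\langle\rho(0)\rangle\big)+iE+O(\kappa^{-2\delta}),\qquad E(t,\lambda)=\int_0^t\langle\rho^2\rangle\,dt'. \tag{22}$$
We estimate $E$ through its $\lambda$-derivative.

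Let $w=w(\lambda)$, $v=v(\mu)$ and $j^-=\Gamma_{22}+p/2$. Differentiate $1-vw=\det\left(\begin{smallmatrix}1&v\\w&1\end{smallmatrix}\right)$ in $t$, column by column, using (7). Since $V$ is traceless and $V(\lambda)-V(\mu)=i(\lambda-\mu)\big(\frac{\lambda+\mu}2\sigma+Q\big)$, we find
$$\begin{gathered}j(\lambda)+j^-(\mu)=(\lambda-\mu)J-\partial_t\log(1-vw),\\ J(\lambda,\mu)=i\big[(\lambda+\mu)\gamma+(qw-rv)(1+\gamma)\big].\end{gathered}\tag{23}$$
Together with (6) and $\Lambda_t=\Gamma_x$, this gives the conservation law
$$\gamma_t=J_x\qquad(\lambda\ne\mu). \tag{24}$$

Differentiate (6) and (23) in $\lambda$, set $\mu=\lambda$, and take means:
$$\partial_\lambda\langle\rho\rangle=\langle\gamma\rangle,\qquad\partial_\lambda\langle j\rangle=\langle J\rangle+\partial_t\Big\langle\frac{v\,\partial_\lambda w}{1-vw}\Big\rangle.$$
Compare this with (21), using $\langle qw-rv\rangle=2\langle\rho\rangle$. The result is
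$$\partial_\lambda\langle\rho^2\rangle=\langle(qw-rv)\gamma\rangle-i\,\partial_t\Big\langle\frac{v\,\partial_\lambda w}{1-vw}\Big\rangle. \tag{25}$$

Define
$$B(\kappa)=\sup_{\lambda\in\Sigma_\kappa}\|w(\lambda)\|_{L^6_tL^\infty_x}.$$
It is finite by (5), and it also bounds $v$, by symmetry. From (25), (4) and (5),
$$|\partial_\lambda E|\lesssim\eta^2B^2+\kappa^{-2}\eta^2. \tag{26}$$

### 7.2. A dispersive estimate

**Lemma 6.** $B(\kappa)\lesssim\kappa^{-1/6}\eta(\kappa)+\eta(\kappa)^2$.

The proof applies the interaction Morawetz argument of [7, 21] to the densities (24). For related estimates on the line, see [12].

*Proof.* Let $\lambda_k=2^k\lambda$ and $u_k=w(\lambda_k)$ for $k=0,1,2$. Put $z(t)=\max_k\|u_k(t)\|_\infty$.

Write $O_l$ for any power series in the $u_k,\bar u_k$ that vanishes to order $l$ and is bounded on a fixed polydisc, uniformly in $\lambda$. The notation $qO_l$ also allows terms $\bar qO_l$. By (4) and (5), for $l\ge2$,
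$$\kappa\|O_l\|_1+\Big|\int_IqO_{l-1}\Big|\lesssim\eta^2z^{l-2}. \tag{27}$$

Put $u_k^\sharp=r-\lambda_ku_k=u_k'+qu_k^2$. At the pair $(\lambda_k,-\bar\lambda_l)$, the density and flux in (24), multiplied by $\epsilon$, are
$$\frac{u_k\bar u_l}{1-\epsilon u_k\bar u_l}\qquad\text{and}\qquad\frac{i\big(u_k\overline{u_l^\sharp}-u_k^\sharp\bar u_l\big)}{1-\epsilon u_k\bar u_l}. \tag{28}$$
Let $(d_0,d_1,d_2)=(2,-3,1)$, so that $\sum d_k=\sum d_k\lambda_k=0$. Set
$$f=\sum d_ku_k,\qquad g=-\sum d_k\lambda_ku_k,\qquad h=\sum d_k\lambda_k^2u_k.$$
Then $g=\sum d_ku_k^\sharp$ and $h=-\sum d_k\lambda_ku_k^\sharp$. Hence $f'=g+qO_2$ and $g'=h+\kappa qO_2$.

Sum (28) with weights $d_kd_l$. Separately, sum it with weights $-d_k\lambda_kd_l$ and take imaginary parts. We obtain exact conservation laws $\mathsf N_t=\mathsf J_x$ and $\mathsf P_t=\mathsf K_x$, where
$$\begin{aligned}\mathsf N&=|f|^2+O_4,&\mathsf J&=2\operatorname{Im}(\bar fg)+\kappa O_4+qO_3,\\ \mathsf P&=\operatorname{Im}(\bar fg)+\kappa O_4,&\mathsf K&=|g|^2-\operatorname{Re}(\bar fh)+\kappa^2O_4+\kappa qO_3.\end{aligned}$$
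Let $\Theta=\operatorname{Re}(\bar fg)$. Direct calculation gives
$$\mathsf N\mathsf K-\mathsf P\mathsf J+\partial_x(|f|^2\Theta)=4\Theta^2+\kappa^2O_6+\kappa qO_5,$$
and
$$\frac d{dt}\big\langle\mathsf P\,\partial_x^{-1}(\mathsf N-\langle\mathsf N\rangle)\big\rangle=-\langle\mathsf N\mathsf K-\mathsf P\mathsf J\rangle+\langle\mathsf N\rangle\langle\mathsf K\rangle-\langle\mathsf P\rangle\langle\mathsf J\rangle.$$
By (27), each of $\kappa\|\mathsf N\|_1$, $\|\mathsf P\|_1$, $|\langle\mathsf J\rangle|$ and $\kappa^{-1}|\langle\mathsf K\rangle|$ is $O(\eta^2)$. Integrating in time, we get
$$\|\Theta\|_{L^2_{t,x}}^2\lesssim\eta^4+\kappa\eta^2B^4.$$

Next, $\partial_x|f|^4=4|f|^2\Theta+qO_5$. Integrate from a minimum point of $|f|$ and use (27):
$$\|f\|_\infty^4\lesssim\|f\|_2^4+\|f\|_\infty\|f\|_2\|\Theta\|_2+\eta^2z^4.$$
Thus $\|f\|_\infty^6\lesssim\|f\|_2^6+\|f\|_2^2\|\Theta\|_2^2+\eta^3z^6$. Since $\|f\|_2^2\lesssim\eta^2/\kappa$, it follows that
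$$\|f\|_{L^6_tL^\infty_x}\lesssim\kappa^{-1/6}\eta+\eta^{2/3}B^{2/3}+\eta^{1/2}B.$$

Finally, since $w(2^n\lambda)\to0$, telescoping gives
$$w(\lambda)=\sum_{n\ge0}(1-2^{-n-1})f(2^n\lambda).$$
We have $\eta(2^n\kappa)\le2^{-n\delta}\eta(\kappa)$, and $B$ is nonincreasing. So $B$ obeys the bound just proved for $f$. As $\eta$ is small, Young's inequality finishes the proof. ∎

### 7.3. Well-posedness

Lemma 6 and (26) give $|\partial_\lambda E|\lesssim\kappa^{-1/3}\eta^4+\eta^6+\kappa^{-2}\eta^2$. By (20),
$$|\partial_\lambda E(t,\lambda)|\lesssim\kappa^{-13/15}\|q(0)\|_{-2/5,\kappa}^2. \tag{29}$$
For each smooth solution, $E\to0$ as $\lambda\to\infty$, because $\|w\|_\infty\to0$. Integrating (29) along the ray from $\lambda$ to infinity gives
$$|E(t,\lambda)|\lesssim\|q(0)\|_{-1/3,\kappa}^2. \tag{30}$$
The right side tends to zero as $\kappa\to\infty$, uniformly on precompact subsets of $H^{-1/3}$.

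Let the data $q_n(0)$ be Cauchy in $H^s$, with $s\ge-\frac13$. Then $\langle\rho_n(0)\rangle$ converges uniformly in $\lambda$. So (22) and (30) verify the assumptions of Lemma 5, and (14) follows.

### 7.4. Ill-posedness in the focusing case

Let $\epsilon=-1$. We add to a constant a narrow, fast wave packet whose negative energy prevents it from dispersing.

Choose $\varphi\in C_c^\infty(-1,1)$ with $\|\varphi\|_4^4>(\sqrt{2\pi}+\|\varphi'\|_2)^2$. A large multiple of any nonzero bump works. For large integers $N$, set $\nu=N^{2/3}$ and
$$q_N(0,x)=1+e^{iNx}\nu\varphi(\nu x),\qquad|x|\le\pi.$$
For $a\le0$ we have $\|q_N(0)-1\|_{H^a}^2\lesssim N^{2/3+2a}$. So the data are bounded in $H^{-1/3}$, and they converge to $1$ in $H^s$ for every $s<-\frac13$.

Let $u=e^{-iNx}q_N$. The quantity $\|u'\|_2^2-\|u\|_4^4$ is a linear combination of the mass, momentum and energy of $q_N$, so it is conserved. By the choice of $\varphi$, it is at most $-cN^2$. Also $\|u\|_2\approx N^{1/3}$. The inequality $\|u\|_4^4\lesssim\|u\|_2^3\|u'\|_2+\|u\|_2^4$ then gives, for all times,
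$$\|u'\|_2\lesssim N,\qquad\|u\|_4^4\approx N^2.$$
Hence the function
$$\theta_N(t)=N^{-2}\int_0^t\langle|q_N|^4\rangle\,dt'$$
satisfies $ct\le\theta_N(t)\le Ct$ for $t>0$.

We first compute $E_N$ at $|\lambda|=L_N:=N^{9/10}$. Put $\mu=\lambda-iN$ and $\psi=e^{iNx}w+\bar u/\mu$. By (1),
$$(\mu+\partial)\psi=\bar u'/\mu-u\,e^{2iNx}w^2.$$
The operator $(\mu+\partial)^{-1}:L^2\to L^\infty$ has norm $O(L_N^{-1/2})$. By (5) and (20), $\|w\|_\infty^2\lesssim L_N^{-1/3}$. Therefore
$$\|u\psi\|_2\lesssim N^{1/3}L_N^{-1/2}\big(1+N^{1/3}L_N^{-1/3}\big)\lesssim N^{-1/12}.$$
Now $\rho=-|u|^2/\mu+u\psi$ and $\mu^2=-N^2(1+o(1))$. So $E_N=-\theta_N+o(1)$ at $|\lambda|=L_N$.

For smaller $|\lambda|$, use (29) with $\|q_N(0)\|_{-2/5,\kappa}^2\lesssim\kappa^{-4/5}+N^{-2/15}$. Integrating along rays gives
$$E_N(t,\lambda)=-\theta_N(t)+O(\kappa^{-2/3})+o(1)\qquad(\lambda\in\Sigma_{R_0},\ \kappa\le L_N), \tag{31}$$
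where $o(1)\to0$ uniformly as $N\to\infty$.

The function $e^{2i\theta_N(t)}q_N$ solves (2) with $2i\dot\theta_N$ added to $p$. Since $j$ is invariant under phase rotation, its phase is $\phi_N+i\theta_N$. Compare it with $e^{-2it}$, the solution of (3) with datum $1$. By (22), (30) and (31), Lemma 5 applies. With (13), we conclude that
$$e^{2i\theta_N(t)}q_N(t)\to e^{-2it}\quad\text{in }H^{-1}.$$
For small $t>0$, the factor $e^{2i\theta_N(t)}$ stays away from $1$. So $q_N(t)$ does not converge to $e^{-2it}$, even as a distribution. ∎

## References

1. J. Adams, *Well-posedness for the NLS hierarchy*, J. Evol. Equ. 24 (2024), Paper 88.
2. C. Bennewitz, *A proof of the local Borg–Marchenko theorem*, Comm. Math. Phys. 218 (2001).
3. J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I, II*, Geom. Funct. Anal. 3 (1993).
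4. A. Chapouto, *A remark on the well-posedness of the modified KdV equation in the Fourier–Lebesgue spaces*, arXiv:1911.00551.
5. J. Colliander, T. Oh, *Almost sure well-posedness of the cubic nonlinear Schrödinger equation below $L^2(\mathbb T)$*, Duke Math. J. 161 (2012).
6. *Cubic NLS on the circle with white-noise initial data: a strong solution*, arXiv:2612.12903.
7. J. Colliander, M. Grillakis, N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009).
8. L. Faddeev, L. Takhtajan, *Hamiltonian Methods in the Theory of Solitons*, Springer, 1987.
9. A. Grünrock, *On the hierarchies of higher order mKdV and KdV equations*, Cent. Eur. J. Math. 8 (2010).
10. Z. Guo, T. Oh, *Non-existence of solutions for the periodic cubic NLS below $L^2$*, arXiv:1510.06208.
11. B. Harrop-Griffiths, R. Killip, M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi 12 (2024), e6.
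12. M. Ifrim, R. Martinez, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS*, arXiv:2608.17156.
13. T. Kato, *Unconditional well-posedness for the fourth order nonlinear Schrödinger type equations on the torus*, arXiv:2501.11455.
14. T. Kato, K. Tsugawa, *Cancellation properties and unconditional well-posedness for the fifth order modified KdV type equations with periodic boundary conditions*, preprint.
15. R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).
16. R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018).
17. F. Klaus, H. Koch, B. Liu, *Well-posedness for the KdV hierarchy*, arXiv:2309.12773.
18. H. Koch, D. Tataru, *Conserved energies for the cubic nonlinear Schrödinger equation in one dimension*, Duke Math. J. 167 (2018).
19. T. Oh, Y. Wang, *On the ill-posedness of the cubic nonlinear Schrödinger equation on the circle*, An. Ştiinţ. Univ. Al. I. Cuza Iaşi Mat. 64 (2018).
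20. T. Oh, Y. Wang, *Global well-posedness of the one-dimensional cubic nonlinear Schrödinger equation in almost critical spaces*, J. Differential Equations 269 (2020).
21. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
22. J.-C. Saut, *Quelques généralisations de l'équation de Korteweg–de Vries, II*, J. Differential Equations 33 (1979).
23. S. Zhang, *Space-time almost periodicity for the defocusing NLS hierarchy via local Toeplitz operators*, arXiv:2611.29931.
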